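\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\title[Osserman's theorem in arbitrary dimension]{Osserman's theorem on the Gauss map\\
for complete minimal hypersurfaces\\ of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem*{Thm*}{Theorem}
\newtheorem*{Prop*}{Proposition}
\newtheorem*{Cor*}{Corollary}
\newtheorem*{Que*}{Question}
\newtheorem{Lem}{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Lem]{Remark}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\boldsymbol{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\begin{document}

\begin{abstract}
Osserman proved that a complete minimal surface in $\R^3$ is a plane if its
Gauss map omits an open set. We extend this to every dimension: a complete
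immersed minimal hypersurface in $\R^{n+1}$ is a hyperplane if its Gauss map
omits a neighborhood of a closed half-equator. For $n\ge3$ this was known for
embedded hypersurfaces with Euclidean volume growth. We assume nothing about
volume, embeddedness, properness, stability or topology, and the proof applies
to every parametric elliptic integrand. As applications we obtain a curvature
estimate and a higher-dimensional counterpart of the completeness lemma: a
complete end with such a Gauss image is a graph of finite total curvature.
\end{abstract}
\maketitle

\section*{Introduction}
We start from two classical results of Osserman \cite{O0,O1,O2}. A complete
minimal surface in $\R^3$ whose Gauss map omits an open set is a plane, as
Nirenberg had conjectured. If the open set is omitted only outside a compact
part of the surface, the total curvature is finite. Both results have the same
source. If $(g,\omega)$ are Weierstrass data and $g$ is bounded, then the flat
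metric $|\omega|^2$ is complete, and complete flat metrics are rigid. At an end
this rigidity is the \emph{completeness lemma} of MacLane and Osserman: a
holomorphic $1$-form on a punctured disk has at worst a pole if every path
tending to the puncture has infinite $|\omega|$-length.

Umehara and Yamada \cite{UY} used the lemma to pass from weak completeness to
completeness for several classes of surfaces with singularities, and Okuyama
and Yamanoi \cite{OY} proved the generalization asked for there. These
arguments, like Fujimoto's four-point theorem \cite{Fu}, need holomorphic data.
We ask what remains true for hypersurfaces of $\R^{n+1}$, where no such data
exist.

For $n\ge3$ it is not enough to omit a small open set, as cylinders over
minimal surfaces show. The natural set to omit is a neighborhood of a
\emph{closed half-equator}, that is, of a rotated copy of
\[
   \{\nu\in S^n\,;\ \nu_1\le 0,\ \nu_2=0\}.
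\]
Moser \cite{Mo} treated Gauss images in a compact part of an open hemisphere.
Solomon \cite{So} proved flatness for area-minimizing hypersurfaces with
vanishing first cohomology whose Gauss map omits a neighborhood of a great
$(n-2)$-sphere. Jost, Xin and Yang \cite{JXY} introduced the half-equator
condition. They proved flatness for embedded hypersurfaces with Euclidean
volume growth that satisfy a Neumann--Poincar\'e inequality, and Ding \cite{D}
removed the last hypothesis. To our knowledge, the case where only completeness
is assumed, as in Osserman's theorem, has remained open for every $n\ge3$.
Completeness alone is a weak hypothesis: complete minimal hypersurfaces can be
embedded without being proper \cite{AM}, and can even be bounded \cite{Cal}.

Let $X=(x,t,y)\colon M^n\to\R\times\R\times\R^{n-1}$ be an immersion of a
connected oriented manifold, with Gauss map $\nu=(\nu_1,\nu_2,\nu')$. We
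identify $T_pM$ with $T_{\nu(p)}S^n$ and write $A=-d\nu$.

\begin{Def}\label{def}
Let $a$ be a smooth field of positive definite symmetric endomorphisms of
$TS^n$. We call $M$ \emph{$a$-minimal} if $\tr(a(\nu)A)=0$. We say that $M$ has
\emph{bounded winding}, with constants $\epsilon\in(0,1]$ and $\Theta$, if
\[
  \nu_1+i\nu_2=re^{i\theta},\qquad r\ge\epsilon,\qquad
  \sup\theta-\inf\theta\le\Theta
\]
for a continuous function $\theta\colon M\to\R$.
\end{Def}

Minimal hypersurfaces correspond to $a=\id$. Critical points of a parametric
elliptic functional $\int\Phi(\nu)$ correspond to $a=\Hess\Phi+\Phi\id$. If the
Gauss map omits a neighborhood of the half-equator above, then $M$ has bounded
winding with $\Theta=2\pi$. Our main result is the following.

\begin{Thm*}
Let $n\ge2$. A complete $a$-minimal hypersurface of bounded winding in
$\R^{n+1}$ is a hyperplane. In particular, a complete immersed minimal
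hypersurface whose Gauss map omits a neighborhood of a closed half-equator is a
hyperplane.
\end{Thm*}

For $n=2$ and parametric integrands, see Jenkins \cite{Je}. Neither of the two
conditions in the definition of bounded winding can be dropped in general
(Remark~\ref{rem:sharp}).

In Section~\ref{sec:appl} we collect the basic tools, and deduce from the
theorem a curvature estimate and the extension of Osserman's second result.
The theorem is proved in Section~\ref{sec:proof}. The role of the flat metric
$|\omega|^2$ is taken over by the fact that $y\colon M\to\R^{n-1}$ is a fiber
bundle with Lipschitz parallel transport. This lets us enclose parts of $M$ in
compact regions, on which the maximum principle applies whatever their volume
may be.

\section{Applications of the theorem}\label{sec:appl}
We normalize $a$ so that $\id\le a\le\Lambda\id$, and put
$Lu:=\tr(a(\nu)\nabla^2u)$. On an $a$-minimal hypersurface,
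\begin{equation}\label{eq:LX}
  L(\phi\circ X)=\tr\bigl(a\,D^2\phi|_{TM}\bigr)
  \qquad\bigl(\phi\in C^2(\R^{n+1})\bigr).
\end{equation}
Define a vector field $\beta$ by
$\langle\beta,v\rangle=\tr((\nabla^{S^n}_va)A)$, so that $|\beta|\le C|A|$.
Differentiating $\tr(aA)=0$ and using the Codazzi equation, we get
$\tr(a\nabla d\nu)=d\nu(\beta)$. Hence
\begin{equation}\label{eq:Lnu}
  L(\phi\circ\nu)=\tr(a\,\nu^*\Hess\phi)+\langle\nabla(\phi\circ\nu),\beta\rangle
\end{equation}
for every smooth function $\phi$ defined locally on $S^n$.

Suppose that a part of $M$ is the graph of a function $f$ over a domain
$\Omega$ in a hyperplane. Then $L=b^{ij}(Df)\partial_i\partial_j$ with $b$
smooth and positive definite, and $Lf=0$. The H\"older estimate for the
gradient \cite[Theorem~13.6]{GT} and the Schauder estimates give
\begin{equation}\label{eq:graph}
  |D^kf|\le C\dist(\cdot,\partial\Omega)^{1-k}\qquad(k\ge2),
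\end{equation}
where $C$ depends only on $n$, $k$, $a$ and $\sup|Df|$. In particular, an
entire solution with bounded gradient is affine.

Assume from now on that $r\ge\epsilon$. Then
\begin{equation}\label{eq:dy}
  dy\,(dy)^{T}=\id-\nu'\otimes\nu'\ge\epsilon^2\id .
\end{equation}
Thus $y$ is a submersion, and a path of length $l$ in $\R^{n-1}$ has
\emph{horizontal lifts}, orthogonal to the fibers, of length at most
$l/\epsilon$. If $M$ is complete, a horizontal lift can be continued until it
meets $\partial M$. Let $h(p,v)$ be the end point of the horizontal lift,
starting at $p$, of the segment from $y(p)$ to $y(p)+v$. If $M$ is complete
without boundary and $\Gamma$ is a fiber of $y$, then
\begin{equation}\label{eq:h}
  h\colon\Gamma\times\R^{n-1}\longrightarrow M\ \text{ is a diffeomorphism},
  \qquad \dist\bigl(p,h(p,v)\bigr)\le|v|/\epsilon .
\end{equation}
Its inverse is obtained by lifting the segments backwards.

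The next lemma is a variant of the construction of convex functions in
\cite{JXY}. The angle $\theta$ was already used in \cite{So}.

\begin{Lem}\label{lem:convex}
Put $\eta:=\epsilon^2/4$ and $\psi_\pm:=\pm\theta+\eta r^{-2}$, so that
$0<\psi_\pm\mp\theta\le1/4$. There is $\lambda>0$, depending only on $n$, $a$
and $\epsilon$, such that
\[
   L\,e^{\lambda\psi_\pm}\ge\lambda\eta\,e^{\lambda\psi_\pm}|A|^2 .
\]
\end{Lem}
\begin{proof}
We compute on $S^n$, with metric $g_0$, and write $\ell=\log r$. The linear
function $\zeta=e^{\ell+i\theta}$ satisfies $\Hess\zeta=-\zeta g_0$. So, as
quadratic forms,
\[
  \Hess\ell=-g_0-d\ell^2+d\theta^2,\qquad \Hess\theta=-2\,d\ell\,d\theta .
\]
Let $\psi=\psi_\pm$ and $m=\eta r^{-2}\in[\eta,1/4]$. Then
$\Hess m=m(2g_0+6d\ell^2-2d\theta^2)$ and $\pm d\theta=d\psi+2m\,d\ell$.
Therefore
\begin{align*}
 \Hess\psi&=2mg_0+2m\,d\ell^2-2\,d\ell\,d\psi-2m(d\psi+2m\,d\ell)^2\\
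  &\ge 2mg_0+m\,d\ell^2-2\,d\ell\,d\psi-d\psi^2
   \ \ge\ 2\eta g_0-(1+\eta^{-1})\,d\psi^2 .
\end{align*}
By \eqref{eq:Lnu}, on $M$ we have
\[
 L\psi\ge2\eta|A|^2-\Lambda(1+\eta^{-1})|\nabla\psi|^2-C|A||\nabla\psi|
 \ge\eta|A|^2-\lambda|\nabla\psi|^2
\]
for large $\lambda$. Since
$Le^{\lambda\psi}\ge\lambda e^{\lambda\psi}(L\psi+\lambda|\nabla\psi|^2)$, the
assertion follows.
\end{proof}

In the rest of this section we assume the theorem. Its proof uses only the
material above.

\begin{Cor*}
Let $M$ be $a$-minimal of bounded winding, not necessarily complete. If the
closed intrinsic ball of radius $R$ about $p$ is compact and misses
$\partial M$, then $|A|(p)\le C/R$, where $C$ depends only on $n$, $a$,
$\epsilon$ and $\Theta$.
\end{Cor*}
\begin{proof}
Otherwise there are $M_k$, $p_k$, $R_k$ with $R_k|A|(p_k)\to\infty$. Let $q_k$
maximize $(R_k-\dist(p_k,\cdot))|A|$ on the ball, and rescale so that
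$|A|(q_k)=1$. Then $|A|\le2$ on balls about $q_k$ whose radii tend to infinity.
By \eqref{eq:graph}, a subsequence converges smoothly, as pointed immersions,
to a complete $a$-minimal hypersurface with $|A|=1$ at the base point. After
multiples of $2\pi$ are subtracted, the functions $\theta$ converge too. So the
limit has bounded winding, which contradicts the theorem.
\end{proof}

The following statement takes the place of the completeness lemma.

\begin{Prop*}
Let $n\ge3$, and let $M$ be a complete $a$-minimal hypersurface of bounded
winding with compact boundary. Then $M$ has finitely many ends. Each of them is
the graph of a function $f$ over the exterior of a bounded set in a hyperplane,
with $|Df|=O(|z|^{-1/2})$ and $|D^2f|=O(|z|^{-3/2})$. In particular,
$\int_M|A|^n<\infty$.
\end{Prop*}
\begin{proof}
By the theorem we may assume $\partial M\ne\emptyset$. Put
$\rho:=\dist(\cdot,\partial M)$ and take $R_0>\max_{\partial M}|X|$. Then
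$\rho\ge|X|-R_0$, and $|A|\le C/\rho$ by the corollary.

\emph{The number of ends.} Fix a unit vector $e\in\R^{n-1}$. We claim that
every component $\Gamma$ of the fiber $y^{-1}(R_0e)$ meets the compact set
$\{\rho\le2R_0/\epsilon\}$. If not, the horizontal lifts from $\Gamma$ of the
rays issuing from $R_0e$ never meet $\partial M$, because $|y|>R_0$ once a
length $2R_0$ of the ray has been passed. Then $h(\Gamma\times\R^{n-1})$ is open
in $M$, is closed by completeness, and misses $\partial M$. This is impossible.
So the fiber has a finite number $N$ of components. By horizontal lifting, each
fiber $y^{-1}(se)$ with $s\ge R_0$ also has $N$ components.

Let $M'$ be the closure of a noncompact component of the complement of a smooth
compact domain containing $\partial M$, and take $R_1>\max_{\partial M'}|X|$.
Starting far from $\partial M'$, a horizontal lift reaches a point of $M'$ with
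$|y|>R_1$. The set $\{|y|>R_1\}\subset\R^{n-1}$ is connected, so further
lifting shows that $M'$ meets $y^{-1}(se)$ for all $s>R_1$. These fibers miss
$\partial M'$, so $M'$ contains a whole component of each. Hence $M$ has at most
$N$ ends. From now on we may assume that it has exactly one.

\emph{Large annuli.} Choose a divergent sequence $p_k$ along which $\psi_+$
tends to its upper limit at infinity and $\nu$ tends to some $\nu_0$. By
Lemma~\ref{lem:convex} and \eqref{eq:Lnu}, for small $\eta_1>0$ the function
\[
   F:=e^{\lambda\psi_+}-\eta_1|\nu-\nu_0|^2
\]
satisfies $LF\ge c|A|^2$ with $c>0$. Its upper limit at infinity is
$F_0:=\lim F(p_k)$. Moreover, $\nu\to\nu_0$ along every divergent sequence on
which $F\to F_0$.

Let $q_k$ be such a sequence and let $B>1$. Consider paths from $q_k$ of length
at most $B\rho(q_k)$ that stay in $\{\rho\ge\rho(q_k)/B\}$. We claim that
\begin{equation}\label{eq:chain}
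  \nu\to\nu_0\quad\text{and}\quad\rho(q_k)|A|\to0
  \qquad\text{uniformly on these paths.}
\end{equation}
Indeed, after rescaling by $\rho(q_k)^{-1}$, each path is covered by a chain of
boundedly many graphs of uniform size. On any limit of the first graph, $F$
attains its maximum $F_0$ at the center. So $F\equiv F_0$ and $A\equiv0$ there,
and the same argument applies to the following graphs in turn.

Let $\pi$ be the orthogonal projection of $M$ to $\Pi:=\nu_0^\perp$, and give
$\Pi$ the norm $|z|_0:=\langle a(\nu_0)^{-1}z,z\rangle^{1/2}$. Apply
\eqref{eq:chain} to the first nine tenths of a shortest path from $q_k$ to
$\partial M$. After rescaling, this part is asymptotically a straight segment
parallel to $\Pi$. So $|\pi(q_k)|_0$ is comparable to $\rho(q_k)$. Annuli in
$\Pi$ are simply connected, because $n\ge3$. Thus \eqref{eq:chain}, the bound
$\rho\ge|X|-R_0$ and path lifting give the following:
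\begin{itemize}
\item[$(*)$] For fixed $B>1$ and $\delta>0$, and all large $k$, the annulus
 $B^{-1}|\pi(q_k)|_0\le|z|_0\le B|\pi(q_k)|_0$ lifts to a graph in $M$ through
 $q_k$ on which $|\nu-\nu_0|<\delta$.
\end{itemize}

\emph{Continuation to infinity.} Since $n\ge3$, the function $|z|_0^{-1/2}$ is
a strict supersolution of $\tr(a(\nu_0)D^2)$. Take $\delta$ so small that
$L|z|_0^{-1/2}\le0$ on all graphs with $|\nu-\nu_0|<\delta$. Put
$R_k:=|\pi(p_k)|_0$. Let $R_k'$ be the supremum of the radii $R$ for which
$R_k/2\le|z|_0<R$ lifts to such a graph through $p_k$. By $(*)$,
$R_k'/R_k\to\infty$.

Suppose that $R_k'<\infty$ for infinitely many $k$. On the graph, the function
$U_k:=\sup\{F\,;\,\rho\ge\sqrt{R_k}\}-F$ is a nonnegative supersolution, and
$U_k(p_k)\to0$. Let $q_k$ minimize $U_k$ over $|z|_0=R_k'/2$. The maximum
principle gives
\[
  U_k\ge U_k(q_k)\Bigl(1-\bigl(R_k/(2|z|_0)\bigr)^{1/2}\Bigr)
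  \qquad(R_k/2\le|z|_0\le R_k'/2).
\]
Evaluating at $p_k$, we find $F(q_k)\to F_0$. Then $(*)$ with $B=4$ extends the
graph to the radius $2R_k'$, a contradiction.

Hence $R_k'=\infty$ for large $k$, and the end is the graph of a function $f$.
As $\delta$ was arbitrarily small, $Df\to0$. By interior estimates,
$D^2f=o(|z|^{-1})$. So each first derivative $w$ of $f$ solves an equation
$b^{ij}w_{ij}+c^iw_i=0$ with $b\to a(\nu_0)$ and $c^i=o(|z|^{-1})$. For large
$|z|$, the function $|z|_0^{-1/2}$ is a supersolution of this equation. Since
$w\to0$, we get $w=O(|z|^{-1/2})$. Interior estimates then give
$D^2f=O(|z|^{-3/2})$.
\end{proof}

\begin{Rem}
Anderson \cite{An} showed that a complete minimal hypersurface with $n\ge3$ and
$\int|A|^n<\infty$ has finitely many ends, each with a limit normal. Together
with the proposition, this gives a characterization. \emph{A complete oriented
minimal hypersurface has finite total curvature if and only if, outside some
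smooth compact domain, the Gauss image of each component omits a neighborhood
of some closed half-equator.}
\end{Rem}

\begin{Rem}\label{rem:sharp}
For $n\ge8$, the entire minimal graphs of Bombieri, De Giorgi and Giusti
\cite{BDG} satisfy $\nu_1>0$. They omit a closed half-equator and have
$|\theta|<\pi/2$. So the condition $r\ge\epsilon$ cannot be weakened to $r>0$.

The condition on $\theta$ is needed for every $n\ge3$. There is a complete
$O(2)\times O(n-1)$-invariant minimal hypersurface, diffeomorphic to
$S^1\times\R^{n-1}$, that is asymptotic to the minimal cone over
$S^1\times S^{n-2}$ (see \cite{Maz}). Along its profile curve, parametrized by
arc length, $v:=|y|$ starts with $v=0$ and $v'=1$, and $r=|v'|$. Since
$\Delta v=(n-2)/v>0$, the function $v'$ has no first zero. At infinity $r^2$
tends to $(n-2)/(n-1)$, so $\inf r>0$. Thus the Gauss map omits a neighborhood
of the boundary of a half-equator. On the universal cover, $\theta$ is
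single-valued but unbounded.
\end{Rem}

\section{Proof of Theorem}\label{sec:proof}
Let $M$ be complete, $a$-minimal and of bounded winding. After rotating the
$(x,t)$-plane, and $a$ with it, we may assume $\sup\theta=0$. Constants in this
section may depend on $n$, $a$, $\epsilon$ and $\Theta$. All hypotheses are
invariant under translations and dilations. Put
\[
  Z:=\{\theta\le-1\},\qquad P:=(t,y)\colon M\to\R^n,\qquad \kappa:=2/\epsilon .
\]
On $M\setminus Z$ we have $\nu_1=r\cos\theta\ge1/\kappa$. So $P$ is a local
diffeomorphism there, with $|v|/\kappa\le|dP(v)|\le|v|$.

A \emph{lift} of a set $D\subset\R^n$ is a continuous map
$\sigma\colon D\to M\setminus Z$ with $P\circ\sigma=\id$. We use the following
standard properties.
\begin{itemize}
\item Two lifts of a connected set that agree at one point coincide. A path in
 $M$ that starts in $\sigma(D)$, and whose projection stays in $D$, stays in
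 $\sigma(D)$.
\item A lift of a convex set is $\kappa$-Lipschitz. By completeness it extends
 continuously to the closure, possibly with values in $Z$.
\item A lift of a compact convex set extends to a neighborhood of that set.
\end{itemize}
If $Z$ is empty, all of $\R^n$ lifts. Then $M$ is an entire graph with bounded
gradient, and it is a hyperplane by \eqref{eq:graph}. So we assume
$Z\ne\emptyset$ and derive a contradiction. Put
\[
  d:=\dist(\cdot,Z),\qquad U:=\sup_Me^{\lambda\psi_+}-e^{\lambda\psi_+},
  \qquad u_0:=1-e^{-\lambda/4}.
\]
Then $\inf U=0$, and $LU\le0$ by Lemma~\ref{lem:convex}. Since
$\sup\psi_+\ge0$,
\begin{equation}\label{eq:u0}
   U\le u_0\quad\Longrightarrow\quad\theta\ge-1/2 .
\end{equation}

We first show that $Z$ cannot touch the side of a long graphical cylinder. It
follows that, seen from a point where $U$ is small, $Z$ forms a wall across the
fibers of $y$. We then approach this wall while keeping $U$ small, which
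contradicts \eqref{eq:u0}.

\subsection*{Long cylinders}
The following lemma is the key step.

\begin{Lem}\label{lem:side}
There are constants $H\ge1$ and $\tau\in(0,1/2)$ with the following property.
Let $\sigma$ be a lift of the cylinder
\[
   Q=\{|t-t_0|\le HR,\ |y-y_0|\le R\},
\]
and assume $\theta\ge-1/2$ on $\sigma(Q)$. Then no point of $Z$ has distance at
most $\tau R$ from $\sigma(Q\cap\{t=t_0\})$.
\end{Lem}
\begin{proof}
We may assume $R=1$, $t_0=0$ and $y_0=0$. Write $H=2T$, where
$T>1+2/\epsilon$ is chosen below. The set $I:=\sigma([-T,T]\times\{0\})$ is an
arc in the fiber $y^{-1}(0)$. By \eqref{eq:h},
\[
   W:=h\bigl(I\times\{|v|\le2\}\bigr)
\]
is compact. Its boundary consists of a side, on which $|y|=2$, and two lids
swept out from the end points of $I$. On the lids,
\begin{equation}\label{eq:lid}
   |t|\ge T-2/\epsilon>1 .
\end{equation}
A horizontal lift from $I$ of a segment of length at most $1$ changes $t$ by at
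most $1/\epsilon$, so its projection stays in $Q$. Hence
\begin{equation}\label{eq:core}
   W\cap\{|y|\le1\}\subset\sigma(Q).
\end{equation}

Let $q$ have distance at most $\tau$ from $\sigma(Q\cap\{t=0\})$. It is joined
to $\sigma(0,0)$ by a path on which $|t|\le\tau$ and $|y|\le1+\tau$. By
\eqref{eq:lid} this path misses $\partial W$. So $q\in W$.

The function $G:=e^{\lambda\psi_-}$ satisfies $LG\ge0$. It is bounded above on
$M$ by a constant $G_1$, because $\theta\ge-\Theta$. Moreover,
$G\le e^{3\lambda/4}$ on $\sigma(Q)$ and $G>e^{\lambda}$ on $Z$. Choose $m\ge1$
with $(2m+2)\epsilon^2\ge n\Lambda+1$. By \eqref{eq:LX} and \eqref{eq:dy},
wherever $1\le|y|\le2$ we have
\[
  L|y|^{-2m}\ge2m|y|^{-2m-2}\bigl((2m+2)\epsilon^2-n\Lambda\bigr)\ge2^{-2m-1},
  \qquad Lt^2\le2\Lambda .
\]
Hence the function
\[
   w:=1-|y|^{-2m}+c_1t^2,\qquad c_1:=2^{-2m-2}/\Lambda,
\]
satisfies $w\ge0$ and $Lw\le0$ on $W':=W\cap\{|y|\ge1\}$, and $w\ge1/2$ on the
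side. Fix $T$ so large that $c_1(T-2/\epsilon)^2\ge1/2$. Then $w\ge1/2$ also on
the part of the lids in $W'$. Together with \eqref{eq:core}, this gives
\[
    G\le e^{3\lambda/4}+2G_1w
\]
on $\partial W'$, and hence on $W'$ by the maximum principle. Whether or not
$q\in W'$, we conclude that
\[
    G(q)\le e^{3\lambda/4}+2G_1(2m\tau+c_1\tau^2).
\]
For small $\tau$ the right-hand side is less than $e^\lambda$, so $q\notin Z$.
\end{proof}

\subsection*{Steep double cones}
We now fix
\[
  \mu:=\tau/\kappa,\qquad K:=2H/\mu,\qquad \|(t,y)\|:=|t|/K+|y| .
\]
Let $E\subset\R^n$ be the open unit ball of this norm. It is a double cone with
vertices $(\pm K,0)$.

For $p\notin Z$, let $s(p)$ be the supremum of the numbers $s$ for which
$P(p)+sE$ has a lift through $p$. Let $\sigma_p$ be the lift of $P(p)+s(p)E$. A
path from $p$ of length less than $s(p)/2$ projects into this set, and so
misses $Z$. Therefore
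\begin{equation}\label{eq:sd}
    0<s(p)\le2d(p)<\infty .
\end{equation}
By maximality, the continuous extension of $\sigma_p$ maps at least one
boundary point of $P(p)+s(p)E$ into $Z$. We call such a boundary point a
\emph{contact point} of $p$.

\begin{Lem}\label{lem:small}
For each compact set $E'\subset E$ and each $\delta'>0$ there is
$\delta\in(0,u_0]$ such that $U(p)\le\delta$ implies $U\le\delta'$ on
$\sigma_p(P(p)+s(p)E')$.
\end{Lem}
\begin{proof}
Suppose that this fails along a sequence $p_k$ with $U(p_k)\to0$. After
translation and dilation, the lifts are graphs of functions $f_k$ on $E$ with
$f_k(0)=0$ and $|Df_k|\le\kappa$. On these graphs $-1<\theta\le0$, so $U$ is a
fixed smooth function of $Df_k$. By \eqref{eq:graph}, a subsequence converges
smoothly on compact subsets of $E$. In the limit $U\ge0$, $LU\le0$ and
$U(0)=0$. The strong maximum principle gives $U\equiv0$, a contradiction.
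\end{proof}

\begin{Lem}\label{lem:vertex}
For each $\vartheta\in(0,1)$ there is $\delta\in(0,u_0]$ such that, if
$U(p)\le\delta$, every contact point $(t_*,y_*)$ of $p$ satisfies
$|y_*-y(p)|<\vartheta s(p)$.
\end{Lem}
\begin{proof}
Normalize $P(p)=0$ and $s(p)=1$, so that $|t_*|/K+|y_*|=1$. Suppose
$|y_*|\ge\vartheta$. Consider the cylinder $Q$ of Lemma~\ref{lem:side} with
\[
   R:=|y_*|/2,\qquad t_0:=t_*,\qquad y_0:=(1-\mu)y_*/2 .
\]
Each of its points has norm at most
\[
  \frac{|t_*|+HR}{K}+|y_*|-\mu R=1-\frac{\mu R}{2}\le1-\frac{\mu\vartheta}{4}.
\]
By Lemma~\ref{lem:small} and \eqref{eq:u0}, we have $\theta\ge-1/2$ on
$\sigma_p(Q)$ if $\delta$ is small in terms of $\vartheta$. The point
$(t_*,(1-\mu/2)y_*)$ lies in $Q\cap\{t=t_0\}$, at distance $\mu R$ from
$(t_*,y_*)$. So the point $\sigma_p(t_*,y_*)\in Z$ has distance at most
$\kappa\mu R=\tau R$ from $\sigma_p(Q\cap\{t=t_0\})$. This contradicts
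Lemma~\ref{lem:side}.
\end{proof}

\subsection*{Approaching the wall}
\begin{Lem}\label{lem:descent}
There are constants $\gamma,c\in(0,1)$, $C_0>0$ and $\delta\in(0,u_0]$ with the
following property. If $U(p)\le\delta$ and $k>0$, there is $q\in M$ such that
\[
  \dist(p,q)\le C_0d(p),\qquad
  U(q)+k\,d(q)^\gamma\le U(p)+(1-c)\,k\,d(p)^\gamma .
\]
\end{Lem}
\begin{proof}
Normalize $P(p)=0$ and $s(p)=1$. Then $d(p)\ge1/2$ by \eqref{eq:sd}. A number
$\vartheta\in(0,1/20]$ is fixed at the end of the proof. For $|v|\le1/20$ put
\[
  z_v:=(3K/4,v),\qquad p_v:=\sigma_p(z_v),\qquad s_v:=s(p_v),\qquad
  E_v:=z_v+s_vE .
\]
By Lemma~\ref{lem:small}, we can choose $\delta$ in terms of $\vartheta$ so
that Lemma~\ref{lem:vertex} applies to $p$ and to all $p_v$. The same holds for
the points $\sigma_p(-3K/4,v)$. Thus $p$ has a contact point $z_*=(t_*,y_*)$
with $|y_*|<1/20$ and $|t_*|>19K/20$. We assume $t_*>0$. In the other case, $t$
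is replaced by $-t$ in what follows.

\emph{The wall.} The lifts $\sigma_{p_v}$ and $\sigma_p$ agree on the convex
set $E_v\cap E$. In particular $z_*\notin E_v$, and so
\[
    1/5\le1-\|z_v\|\le s_v\le\|z_*-z_v\|\le7/20 .
\]
For any $v$ and $v'$, the point $z_v$ lies in $E\cap E_v\cap E_{v'}$. Hence all
these lifts fit together to a lift $\sigma$ of $E\cup\bigcup_vE_v$, and
$|s_v-s_{v'}|\le|v-v'|$.

Let $(t',y')$ be a contact point of $p_v$. By Lemma~\ref{lem:vertex},
$|y'-v|<\vartheta s_v$. If $t'\le3K/4$, then $t'>0$ and
$\|(t',y')\|\le3/4+1/10<1$. This is impossible, since $\sigma_p(E)$ misses $Z$.
Hence
\[
   \omega(v):=3K/4+(1-\vartheta)Ks_v<t'\le3K/4+Ks_v .
\]
So $(\omega(v),v)$ has distance at most $(K+1)\vartheta s_v\le K\vartheta$ from
$(t',y')$.

The function $\omega$ is continuous and at most $11K/10$. The compact region
\[
   D:=\{(t,y)\,;\ |y|\le1/20,\ -K/2\le t\le\omega(y)\}
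\]
lies in the domain of $\sigma$ and contains $0$ in its interior. We identify it
with $\sigma(D)$, and call $\{t=\omega(y)\}$ its top. Moving first in $y$ and
then in $t$, we reach any point of $D$ from $p$ within length $2\kappa K$. With
$C_0:=4\kappa K$ we obtain
\begin{equation}\label{eq:wall}
 \dist(p,\cdot)\le C_0d(p)\ \text{ on }D,\qquad
 d\le2\kappa K\vartheta\,d(p)\ \text{ on the top of }D.
\end{equation}

\emph{A barrier.} Let $\chi:=t-800K|y|^2$. On $D$ we have $\chi\le2K$,
$|\nabla\chi|\ge1/\kappa$ and, by \eqref{eq:LX}, $L\chi\ge-1600Kn\Lambda$. On
the part of $\partial D$ outside the top, $\chi\le-K/2$. Put
\[
  \alpha:=1600Kn\Lambda\kappa^2,\qquad
  \phi:=e^{-2\alpha K}\bigl(e^{\alpha\chi}-e^{-\alpha K/2}\bigr).
\]
Then $L\phi\ge0$ and $\phi\le1$ on $D$, and $\phi\le0$ on $\partial D$ outside
the top. The number $c_0:=\phi(p)\in(0,1)$ does not depend on $p$ or on
$\vartheta$.

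\emph{Choice of the constants.} Put $c:=c_0/8$. Choose $\gamma\in(0,1)$ with
$(1+C_0)^\gamma\le1+c_0/8$. Then choose $\vartheta$ with
$(2\kappa K\vartheta)^\gamma\le1/2$. This determines $\delta$.

Suppose that no $q\in D$ satisfies the second inequality of the lemma. Then
\[
   V:=\frac{U-U(p)}{k\,d(p)^\gamma}>1-c-\Bigl(\frac{d}{d(p)}\Bigr)^{\gamma}
   \qquad\text{on }D.
\]
By \eqref{eq:wall}, $V>1/2-c$ on the top. Since $d\le(1+C_0)d(p)$ on $D$, we
also have $V>-c_0/4$ on all of $D$. Therefore $V\ge\phi/2-c_0/4$ on
$\partial D$. As $L(V-\phi/2)\le0$, the same inequality holds at $p$. This
gives $0=V(p)\ge c_0/4$, a contradiction.
\end{proof}

\subsection*{End of the proof}
We finish with a descent in the manner of Ekeland's variational principle
\cite{Ek}. Since $\inf U=0$, there is $p_0$ with $U(p_0)\le\delta/2$, where
$\delta$ is as in Lemma~\ref{lem:descent}. Choose $k>0$ with
$k\,d(p_0)^\gamma\le\delta/2$, and put $\Psi:=U+k\,d^\gamma$. As long as
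$\Psi(p_j)\le\delta$, Lemma~\ref{lem:descent} gives a point $p_{j+1}$ with
\[
   \dist(p_j,p_{j+1})\le C_0d(p_j),\qquad
   \Psi(p_{j+1})\le\Psi(p_j)-c\,k\,d(p_j)^\gamma .
\]
So the process never stops, and $\sum d(p_j)^\gamma<\infty$ because $\Psi\ge0$.
Since $\gamma<1$, also $\sum d(p_j)<\infty$. By completeness, $p_j$ converges
to a point $p_\infty$ with $d(p_\infty)=0$, that is, $\theta(p_\infty)\le-1$.
On the other hand $U(p_\infty)\le\delta\le u_0$, so $\theta(p_\infty)\ge-1/2$
by \eqref{eq:u0}. This contradiction proves the theorem. \qed

\begin{Rem}
The lower bound on $r$ is used throughout the proof, and
Remark~\ref{rem:sharp} shows that it is needed for minimal hypersurfaces when
$n\ge8$. For $n=2$ it is not needed, by \cite{O1}. We leave the remaining
dimensions open.

\begin{Que*}
Let $3\le n\le7$. Can the Gauss map of a complete nonflat minimal hypersurface
in $\R^{n+1}$ omit a closed half-equator?
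\end{Que*}
\end{Rem}

\end{document}
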